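# A proof of the minimum-degree conjectures of Jung and Bondy on longest cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a longest cycle in a $k$-connected graph $G$ with $n$ vertices and minimum degree $\delta$. We prove Jung's conjecture: if $G-C$ contains a path on $k-1$ vertices, then $|C|\ge k(\delta-k+2)$. We also determine all extremal graphs. We deduce Bondy's conjecture, in its minimum-degree form, for all $n$ and $k$: if $\delta\ge (n+k(k-1))/(k+1)$, then $G-C$ has no path on $k$ vertices. Finally, we prove Smith's conjecture, that two longest cycles share at least $k$ vertices, whenever $k\ge n^{2/3}$.

## 1. Introduction

Dirac [3] proved that a non-Hamiltonian 2-connected graph with minimum degree $\delta$ has a cycle of length at least $2\delta$. The bound is attained by $K_\delta\vee mK_1$ and $K_2\vee mK_{\delta-1}$ for large $m$. Generalizations of these two graphs appear in the stability theorem of Ma and Ning [9], who asked for analogous structure at higher connectivity.

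Higher connectivity alone does not improve Dirac's bound, as $K_\delta\vee mK_1$ shows. Two classical conjectures predict what it gives when the cycle leaves a long enough path uncovered.

**Jung's conjecture** (1990; see [7, 10]). If $C$ is a longest cycle of a $k$-connected graph $G$, and $G-C$ contains a path on $k-1$ vertices, then $|C|\ge k(\delta-k+2)$.

**Bondy's conjecture** (1980 [1], minimum-degree form). If $C$ is a longest cycle of a $k$-connected graph $G$ on $n$ vertices with $\delta\ge \frac{n+k(k-1)}{k+1}$, then $G-C$ contains no path on $k$ vertices.

The cases $k=1,2$ of Bondy's conjecture are Dirac's Hamiltonicity theorem [3] and the dominating cycle theorem of Nash-Williams [12]. Bondy's conjecture was known for $k\le 3$, and Jung's for $k\le 6$; see [10] for the history. The best general results are those of Ma, Ning and Zhao [10]. They proved Jung's conjecture when $\delta\ge 6k$, and Bondy's conjecture when $n\ge 5k^2+7k$.

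We prove both statements without restriction, and we characterize equality in the first.

For $a,b\ge2$, let $\mathcal G(a,b)$ be the class of graphs $G$ having a set $S$ of $a$ vertices such that $G-S$ is a disjoint union of more than $a$ copies of $K_{b-1}$, each completely joined to $S$. The edges inside $S$ are arbitrary. Such a graph has connectivity $a$, minimum degree $a+b-2$ and circumference $ab$. Deleting any longest cycle leaves disjoint copies of $K_{b-1}$.

**Theorem 1.** *Let $k\ge2$, let $G$ be a $k$-connected graph with minimum degree $\delta$, and let $C$ be a longest cycle of $G$. If $G-C$ contains a path on $k-1$ vertices, then*
$$|C|\ge k(\delta-k+2).$$
*Equality holds if and only if $\delta\ge 2k-2$ and $G\in\mathcal G(k,\delta-k+2)\cup\mathcal G(\delta-k+2,k)$.*

**Theorem 2.** *Let $k\ge2$, and let $G$ be a $k$-connected graph on $n$ vertices with minimum degree at least $\frac{n+k(k-1)}{k+1}$. Then for every longest cycle $C$, the graph $G-C$ contains no path on $k$ vertices.*

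Theorem 2 is sharp, as shown by the known examples $K_k\vee(k+1)K_t$ with $t\ge k$.

The method also applies to **Smith's conjecture** (see [5]), which says that any two longest cycles in a $k$-connected graph, $k\ge2$, share at least $k$ vertices. This was known for $k\le 8$ (see [11]) and, by a theorem of Gutiérrez [6], for $k\ge(n+30)/9$. The best general lower bound is $k/600$, due to Ma, Ning and Zhao [11]. We lower the connectivity needed for the exact result from linear in $n$ to $n^{2/3}$. We also obtain the conjecture asymptotically whenever $k/\sqrt n\to\infty$.

**Theorem 3.** *Let $k\ge2$, and let $X,Y$ be longest cycles in a $k$-connected graph on $n$ vertices.*

*(a) If $n\le k^2/2$, then $X$ and $Y$ share more than $k-n/k$ vertices.*

*(b) If $n\le k^{3/2}$, then $X$ and $Y$ share at least $k$ vertices.*

Bondy originally stated his conjecture with a weaker hypothesis, on the degree sums of $k+1$ independent vertices. We do not prove that version. Theorem 2 is the form stated as Conjecture 1 in [10].

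**Method.** Earlier arguments bound $|C|$ by counting edges between $C$ and suitably chosen vertices outside it; see Nikoghosyan [13] and Ma, Ning and Zhao [10]. We add two new ingredients.

- Lemma 4 shows that one may count paths in fans instead of edges, even though different fans may intersect arbitrarily.
- Lemma 5 supplies a path whose fans are all large, unless $G-C$ has a dense subgraph. Its proof slides a path through the graph and deletes vertices of small degree. The deletion step is in the spirit of Kopylov [8].

A dense subgraph is then handled by a standard attachment argument, as in Fan [4].

## 2. Conventions and quoted results

Graphs are finite and simple. A *$p$-path* is a path on $p$ vertices. The *length* of a path is its number of edges. We write $|H|$ for the number of vertices of $H$, and $N(H)$ for the set of vertices outside $H$ with a neighbour in $H$.

An *ear* of a cycle $C$ is a path of length at least 2 whose ends are distinct vertices of $C$ and whose interior avoids $C$. It is an *$H$-ear* if its interior lies in $H$. Replacing an arc by an ear gives the following fact.

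$(*)$ *If an ear of a longest cycle $C$ has length $\ell$, then both arcs of $C$ between its ends have length at least $\ell$.*

We use Menger's theorem, Dirac's theorems, and three standard facts:

- A graph with minimum degree $\delta\ge2$ has a cycle of length greater than $\delta$.
- Two longest paths in a connected graph intersect.
- Two longest cycles in a 2-connected graph share at least two vertices.

We also use two published results on paths between prescribed vertices.

**Theorem A** (Bondy and Jackson [2]). *Let $B$ be 2-connected or a single edge. If all but at most one of its vertices have degree at least $d$, then any two distinct vertices of $B$ are joined by a path of length at least $d$.*

The result in [2] covers $|B|\ge4$. For $|B|\le3$ the graph is complete and the statement is immediate.

**Theorem B** (Fan [4]; see [9, Theorem 2.2]). *Let $x,y$ be distinct vertices of a 2-connected graph $J$, and let $r$ be the average degree of the other vertices. A longest $x$–$y$ path has length at least $r$. If equality holds, then $J+xy$ is a union of copies of $K_{r+1}$ that pairwise share exactly $x$ and $y$.*

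Theorem B is needed only for the equality statement in Theorem 1.

## 3. Counting with fans

Let $C$ be a longest cycle of $G$, and let $W=v_1\dots v_p$ be a path in $G-C$. Put
$$G_i=G-\bigl(V(W)\setminus\{v_i\}\bigr).$$
A *fan at $v_i$* is a family of paths in $G_i$ from $v_i$ to $C$ that pairwise share only $v_i$, each meeting $C$ only in its last vertex.

Number the vertices of $C$ by $1,\dots,|C|$. For each $i$, choose a fan $F_i$ at $v_i$ with as many paths as possible. Subject to this, minimize the sum of the numbers of its ends on $C$. Let $A_i$ be the set of these ends, and put
$$Z=\bigcup_{i=1}^p A_i,\qquad r(x)=|\{i:x\in A_i\}|\quad(x\in Z).$$

**Lemma 4.** *Any two distinct vertices $x,y\in Z$ are joined by an ear that meets $W$ and has length at least $1+\frac{r(x)+r(y)}2$. Consequently, if $|Z|\ge2$, then*
$$|C|\ge |Z|+\sum_{i=1}^p|A_i|. \tag{1}$$

*Proof.* We first show that if $x\in A_i$, $y\in A_j$ and $x\ne y$, then some ear from $x$ to $y$ meets $W$ and has length at least $|i-j|+2$. If $i=j$, two paths of $F_i$ form such an ear.

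Suppose $i\ne j$. Obtain $G'$ from $G$ by deleting all vertices of $W\cup C$ except $v_i,v_j,x,y$. If $G'$ contains two disjoint paths from $\{v_i,v_j\}$ to $\{x,y\}$, they form the required ear together with $W[v_i,v_j]$.

Otherwise, by Menger's theorem, one vertex $w$ meets every path from $\{v_i,v_j\}$ to $\{x,y\}$ in $G'$. Let $P\in F_i$ end at $x$, and let $Q\in F_j$ end at $y$. Then $w$ lies on both $P$ and $Q$, so it lies outside $W\cup C$. By symmetry, assume that $x$ has a smaller number than $y$.

No path $Q'\in F_j\setminus\{Q\}$ meets $P[w,x]$. Indeed, $Q'$ avoids $w$. So if it met $P[w,x]$ at $u$, then $Q'[v_j,u]\cup P[u,x]$ would contain a $v_j$–$x$ path in $G'-w$.

We may therefore replace $Q$ in $F_j$ by a $v_j$–$x$ path inside $Q[v_j,w]\cup P[w,x]$. This gives a fan of the same size with a smaller sum, a contradiction. The first assertion follows.

Now let $i_1,i_2$ be the least and greatest indices $i$ with $x\in A_i$. Define $j_1,j_2$ likewise for $y$. Then
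$$(i_2-j_1)+(j_2-i_1)=(i_2-i_1)+(j_2-j_1)\ge r(x)+r(y)-2.$$
One of the two terms on the left is at least half of the right side. Hence there is an ear of length at least $1+\frac{r(x)+r(y)}2$.

Finally, apply $(*)$ to each arc of $C$ between consecutive vertices of $Z$, and sum. This gives $|C|\ge |Z|+\sum_{x\in Z}r(x)$, which is (1). ∎

## 4. Choosing the path

Call a $p$-path $W$ *closed* in a graph $H$ if every nonempty set $R\subseteq V(H)\setminus V(W)$ contains a vertex with at most $p-1$ neighbours in $R\cup V(W)$.

**Lemma 5.** *Let $p\ge1$, and let $H$ be a graph containing a $p$-path.*

*(a) If $H$ has no $(p+1)$-path, then every $p$-path is closed in $H$.*

*(b) If $H$ has no subgraph of minimum degree at least $p$, then some $p$-path is closed in $H$.*

*Proof.* (a) Let $W=v_1\dots v_p$. Suppose that $R$ is a nonempty set disjoint from $W$, and that every vertex of $R$ has at least $p$ neighbours in $R\cup V(W)$. Take a longest path $u_1\dots u_t$ in $H[R]$; note that $t\le p$.

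The vertex $u_t$ has at most $t-1$ neighbours in $R$, and hence at least $p-t+1$ on $W$. So it is adjacent to some $v_i$ with $i\le t$. Then $u_1\dots u_tv_i\dots v_p$ has at least $p+1$ vertices, a contradiction.

(b) We use induction on $|H|$. By (a), we may assume that $H$ has a $(p+1)$-path. Call a vertex *low* if its degree in $H$ is at most $p-1$. By hypothesis a low vertex exists.

We claim that $H-v$ has a $p$-path for some low vertex $v$. This is clear if no $(p+1)$-path contains a low vertex. Otherwise, choose a $(p+1)$-path $u_0\dots u_p$ and a low vertex $u_i$ on it with $i$ as small as possible.

If $u_0$ or $u_p$ is low, take it as $v$. If neither is low, then $i\ge1$, and $u_p$ has a neighbour $u\notin\{u_1,\dots,u_{p-1}\}$. Now $u_1\dots u_pu$ is a $(p+1)$-path on which $u_i$ occurs one position earlier. This contradiction proves the claim.

By induction, $H-v$ has a closed $p$-path $W$. It is also closed in $H$. For a set $R$ containing $v$, the vertex $v$ has the required property. For any other $R$, use the fact that $W$ is closed in $H-v$. ∎

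**Lemma 6.** *Let $C$ be a longest cycle in a graph $G$ with minimum degree $\delta$. Let $W$ be a closed $p$-path in a component $H$ of $G-C$. Then $|A_i|\ge\delta-p+1$ for every $i$. In particular, if $p\le\delta-1$, then*
$$|C|\ge(p+1)(\delta-p+1). \tag{2}$$

*Proof.* By the fan form of Menger's theorem, some set $T\subseteq V(G_i)\setminus\{v_i\}$ of size $|A_i|$ meets every path from $v_i$ to $C$ in $G_i$. Let $K$ be the component of $G_i-T$ containing $v_i$, and put $R=V(K)\setminus\{v_i\}$.

Since $K$ avoids $C$, we have $R\subseteq V(H)\setminus V(W)$. Every neighbour in $G$ of a vertex of $K$ lies in $R\cup V(W)\cup T$.

Some vertex of $K$ has at most $p-1$ neighbours in $R\cup V(W)$. If $R$ is empty, take $v_i$; otherwise use the fact that $W$ is closed. Hence $\delta\le p-1+|T|$, which proves the first statement.

If $p\le\delta-1$, then $|Z|\ge\delta-p+1\ge2$, and (2) follows from (1). ∎

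When $W$ is a longest path of $G-C$, inequality (2) is a theorem of Nikoghosyan [13]. That bound deteriorates when the longest path is long. Lemma 5(b) allows us to use a shorter path, and the next lemma handles the case in which Lemma 5(b) does not apply.

**Lemma 7.** *Let $k\ge2$, and let $C$ be a longest cycle in a $k$-connected graph $G$. If $G-C$ has a subgraph of minimum degree at least $d$, where $d\ge k-1$, then $|C|\ge k(d+2)$.*

*Proof.* Let $B$ be an end-block of a component of this subgraph, allowing $B$ to be the whole component. All but at most one of its vertices have degree at least $d$ in $B$. Thus $|B|\ge d+1\ge k$. Also $|C|>k$.

By Menger's theorem there are $k$ disjoint paths from $B$ to $C$, meeting $B\cup C$ only in their ends. By Theorem A, any two of them extend through $B$ to an ear of length at least $d+2$. Their ends cut $C$ into $k$ arcs, each of length at least $d+2$ by $(*)$. ∎

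## 5. The conjectures of Jung and Bondy

In this section and the next, put $\lambda=\delta-k+2$. Since $\delta\ge k$, we have $\lambda\ge2$.

**Proof of the inequality in Theorem 1.** We must show that $|C|\ge k\lambda$.

If $\lambda<k$, the hypotheses also hold with $\lambda$ in place of $k$. The conclusion is unchanged, because $\lambda(\delta-\lambda+2)=\lambda k$. So we may assume that $k\le\lambda$.

Let $H$ be any component of $G-C$ containing a $(k-1)$-path. If $H$ has a subgraph of minimum degree at least $\lambda-1$, then Lemma 7 gives $|C|\ge k(\lambda+1)>k\lambda$.

Otherwise, let $h$ be the number of vertices in a longest path of $H$, and put $p=\min\{h,\lambda-1\}$. Then $H$ has a closed $p$-path, by Lemma 5(a) if $p=h$ and by Lemma 5(b) if $p=\lambda-1$. Since $k\le p+1\le\lambda\le\delta$, Lemma 6 gives
$$|C|\ge(p+1)\bigl(k+\lambda-(p+1)\bigr)\ge k\lambda. \tag{3}$$
The last inequality is strict unless $p+1\in\{k,\lambda\}$. ∎

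As in [10], Bondy's conjecture is now derived from Jung's.

**Proof of Theorem 2.** The degree hypothesis is equivalent to
$$n\le(k+1)\lambda-2.$$
Suppose that a component $H$ of $G-C$ has a longest path on $h\ge k$ vertices.

If $h\ge\lambda-1$, then Theorem 1 gives $n\ge |C|+h\ge(k+1)\lambda-1$, a contradiction.

Otherwise $k+1\le h+1\le\lambda-1$. By Lemmas 5(a) and 6,
$$|C|\ge(h+1)\bigl(k+\lambda-(h+1)\bigr)\ge(k+1)(\lambda-1).$$
Hence $n\ge|C|+k\ge(k+1)\lambda-1$, again a contradiction. ∎

## 6. The extremal graphs

**Lemma 8.** *Let $C$ be a cycle in a 2-connected graph $G$, let $H$ be a component of $G-C$, and let $b\ge2$. Suppose that every vertex of $H$ has degree at least $|N(H)|+b-2$ in $G$. Suppose also that every $H$-ear between cyclically consecutive vertices of $N(H)$ has length at most $b$. Then $H\cong K_{b-1}$, and $H$ is completely joined to $N(H)$.*

*Proof.* Take consecutive vertices $x,y$ of $N(H)$, and let $J=G[V(H)\cup\{x,y\}]+xy$. Every vertex of $H$ has degree at least $b$ in $J$.

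If $J$ is 2-connected, then equality holds in Theorem B with $r=b$. Since $H$ is connected, $H\cong K_{b-1}$. The degree condition then forces all edges between $H$ and $N(H)$.

Suppose that $J$ is not 2-connected. Neither $x$ nor $y$ is a cut vertex of $J$, so $J$ has an end-block $B$ contained in $H$. It is also a block of $H$. By Theorem A, any two vertices of $B$ are joined in $B$ by a path of length at least $b$.

Each component of $H-B$ has exactly one neighbour in $B$. For $u\in V(B)$, let $H_u$ consist of $u$ and the components of $H-B$ adjacent to $u$. These connected sets partition $V(H)$.

The edges from $C$ to $H$ cannot all end in one set $H_u$, since $u$ would then be a cut vertex of $G$. Hence some two consecutive vertices of $N(H)$ have neighbours in two different sets $H_u,H_{u'}$, respectively. They are joined through $B$ by an $H$-ear of length at least $b+2$, a contradiction. ∎

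**Proof of the equality statement in Theorem 1.** The listed graphs have circumference $k\lambda$. Conversely, suppose that $G$ satisfies the hypotheses and has circumference $k\lambda$. Assume first that $k\le\lambda$.

*Step 1. Let $C$ be any longest cycle, and let $H$ be a component of $G-C$ containing a $(k-1)$-path. Then, for some $(a,b)\in\{(k,\lambda),(\lambda,k)\}$, the graph $H$ is a $K_{b-1}$ completely joined to $N(H)$, and $N(H)$ cuts $C$ into $a$ arcs of length $b$.*

Equality holds in (3). So $H$ has a closed $p$-path, where $b=p+1$ and $a=\delta-p+1$ are $k$ and $\lambda$ in some order. Equality also holds in (1), and therefore $A_1=\dots=A_p=Z$ and $|Z|=a$.

By Lemma 4 and $(*)$, every arc between consecutive vertices $x,y\in Z$ has length exactly $b$. Moreover, $x$ and $y$ are joined by an $H$-ear $P$ of length $b$.

Suppose that an interior vertex $z$ of this arc has a neighbour in $H$. Take a shortest path through $H$ from $z$ to the interior of $P$. Together with the two parts of $P$, it gives an $x$–$z$ ear and a $z$–$y$ ear of total length at least $b+2$. This contradicts $(*)$.

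Thus $N(H)=Z$. Since $\delta=a+b-2$, Lemma 8 completes Step 1.

Fix such $C$ and $H$, and put $S=N(H)$.

*Step 2. The interior of each of the $a$ arcs is a component of $G-S$, is a $K_{b-1}$, and is completely joined to $S$.*

Let the arc have ends $x,y$ and interior $I$. Replace $I$ by a spanning path of $H$ to obtain a longest cycle $C'$. Since $|I|=b-1\ge k-1$, Step 1 applies to the component $H'$ of $G-C'$ containing $I$, with some parameters $(a',b')$.

We have $b'\ge b$ because $H'$ contains $I$. We have $b'\le b$ because $x,y\in N(H')$ are joined by an arc of $C'$ of length $b$. Thus $V(H')=V(I)$. Both $N(H')$ and $S$ consist of every $b$-th vertex of $C'$, starting at $x$. So $N(H')=S$, which proves Step 2.

*Step 3. $G\in\mathcal G(a,b)$.*

Let $H''$ be any component of $G-C$. By Step 2, $N(H'')\subseteq S$. Also by Step 2, any two vertices of $S$ are the ends of an arc of length $b$ on some longest cycle with vertex set $V(C)$. So every $H''$-ear has length at most $b$.

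Lemma 8 gives $H''\cong K_{b-1}$, and the minimum degree forces $H''$ to be completely joined to $S$. This proves Step 3.

Finally, suppose that $\lambda<k$. Applying the above with $\lambda$ in place of $k$ gives $G\in\mathcal G(\lambda,k)\cup\mathcal G(k,\lambda)$. Graphs in the first class are not $k$-connected. Graphs in the second have no $(k-1)$-path outside a longest cycle. So equality requires $\lambda\ge k$, that is, $\delta\ge2k-2$. ∎

## 7. Intersections of longest cycles

We now prove Theorem 3. Let $G$ be the graph. If $n\le2k$, then $G$ is Hamiltonian by Dirac's theorem and there is nothing to prove. So assume $n>2k$. In case (b) this forces $k>4$. Hence $n\le k^2/2$ in both cases.

Put $c=|X|$, $M=V(X)\cap V(Y)$ and $m=|M|$. We may assume that $2\le m\le k-1$. Note that $c>k$ and $n\ge2c-m$.

Let $q-1$ be the largest number of vertices in a path that is disjoint from some longest cycle of $G$. Then $q\ge2$. The set $M$ cuts each of $X$ and $Y$ into $m$ arcs, which we call *segments*. The interior of a segment avoids the other cycle. So every segment has length at most $q$, and $c\le qm$.

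By Theorem 1,
$$c\ge j(k-j+2)\qquad\text{for }2\le j\le\min\{q,k\}.$$
For $j=\lfloor k/2\rfloor+1$, the right side exceeds $k^2/4+k$. But $c\le(n+m)/2<k^2/4+k/2$. Therefore $q\le k/2$. Putting $a=k-q+2$, we obtain
$$qa\le c\le qm,\qquad n\ge 2qa-k+1. \tag{4}$$

**Proof of (a).** Since $a>k/2$, (4) gives $n>(q-1)k$. Hence $m\ge a=k-q+2>k-n/k$. ∎

**Proof of (b).** We derive a contradiction from $m\le k-1$. Put $s=c-qa$ and $t=qm-c$. These are nonnegative, and
$$s+t=q(m-a)\le q(q-3). \tag{5}$$

Call a segment *full* if it has length $q$. Each of $X,Y$ has at most $t$ segments that are not full. Write $J^\circ$ for the interior of an arc $J$.

Two longest paths in a connected graph intersect, so the definition of $q$ gives the following.

$(\dagger)$ *If $C'$ is a longest cycle, then two disjoint $(q-1)$-paths in $G-C'$ lie in different components of $G-C'$.*

Say that a full $X$-segment $J$ *fits* an arc $I$ of $Y$ if $I$ has length $q$ and each end of $J^\circ$ is adjacent to both ends of $I$. In that case, replacing $I^\circ$ by $J^\circ$ in $Y$ gives a longest cycle.

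**Claim 1.** *Every full $X$-segment $J$ fits at least $a-3s-t-1$ segments of $Y$.*

Apply Section 3 to the cycle $Y$ and the path $J^\circ=v_1\dots v_{q-1}$. This is a longest path in $G-Y$, so Lemmas 5(a) and 6 give $|A_i|\ge a$ for all $i$. Its ends have no neighbours outside $J^\circ\cup Y$. Hence $A_1$ and $A_{q-1}$ are their neighbourhoods on $Y$.

Write $|Z|=a+e$, and consider the $a+e$ arcs of $Y$ between consecutive vertices of $Z$. Lemma 4 bounds their lengths from below. Each of these bounds is at most $q$, and their sum is at least $qa+e$. Since $c=qa+s$, we have $e\le s$, and at most $s-e$ arcs are longer than $q$.

At most $2e$ vertices of $Z$ lie outside $A_1\cap A_{q-1}$. So at least
$$(a+e)-4e-(s-e)\ge a-3s$$
arcs have length at most $q$ and both ends in $A_1\cap A_{q-1}$. By $(*)$ they have length exactly $q$, so $J$ fits them.

Let $I$ be one of these arcs. If $I^\circ$ avoids $M$, then $I$ is a segment of $Y$. Suppose instead that $I^\circ$ contains some $y\in M$. Let $J'$ be the $X$-segment starting at $y$, in a fixed orientation of $X$. If $J'$ were full and different from $J$, then after replacing $I^\circ$ by $J^\circ$, the paths $I^\circ$ and $J'^\circ$ would contradict $(\dagger)$.

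So there are at most $t+1$ possibilities for $y$. Thus at most $t+1$ of our arcs fail to be segments, which proves Claim 1.

**Claim 2.** $a\le 3(s+t)+2$.

Suppose not. By Claim 1, every full $X$-segment fits at least $2t+2$ segments of $Y$.

At least $2t+1$ segments of $Y$ are fitted by two or more full $X$-segments. Otherwise, each of the at least $m-t$ full $X$-segments would fit two segments fitted by no other. That would give $2(m-t)\le m$, contrary to $m\ge a>3t$.

For each such twice-fitted segment $I$, let $H_I$ be the component of $G-X$ containing $I^\circ$. By $(\dagger)$, it contains the interior of no other full $Y$-segment. At most $t$ of these components meet a $Y$-segment that is not full. We can therefore select $t+1$ twice-fitted segments $I$ with
$$V(H_I)\cap V(Y)=V(I^\circ).$$

By $k$-connectivity, each $H_I$ has at least $k>m$ neighbours on $X$. So it has a neighbour in the interior of some $X$-segment $S_I$. There are two cases.

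- Some $S_I$ is full. Choose $J\ne S_I$ fitting $I$, and replace $I^\circ$ by $J^\circ$ in $Y$. The resulting longest cycle avoids the connected set $H_I\cup S_I^\circ$. This set contains two disjoint $(q-1)$-paths, contrary to $(\dagger)$.

- No $S_I$ is full. Then $S_I=S_{I'}$ for two selected segments $I\ne I'$. Replace their interiors by the interiors of two distinct full $X$-segments that fit them. The resulting longest cycle avoids the connected set $H_I\cup S_I^\circ\cup H_{I'}$. This set contains $I^\circ$ and $I'^\circ$, again contrary to $(\dagger)$.

This proves Claim 2.

By Claim 2 and (5),
$$k=a+q-2\le3q^2-8q<3(q-1)^2.$$
Thus $q>u+1$, where $u=\sqrt{k/3}$. The function $x(k-x+2)$ is increasing for $x\le k/2$, so (4) gives
$$n>2(u+1)(k-u+1)-k+1=\frac{2}{\sqrt3}\,k^{3/2}+\frac k3+3>k^{3/2}.$$
This contradiction proves (b). ∎

Adding one vertex adjacent to all others turns longest paths into longest cycles. It raises the connectivity and the minimum degree by one. Theorems 1 and 3 therefore give the following path versions. The second confirms Hippchen's conjecture in the stated range.

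**Corollary 9.** *Let $k\ge1$, and let $G$ be a $k$-connected graph with $n$ vertices and minimum degree $\delta$.*

*(a) If $P$ is a longest path and $G-P$ contains a $k$-path, then $P$ has at least $(k+1)(\delta-k+2)-1$ vertices.*

*(b) If $k\ge n^{2/3}$, then any two longest paths share at least $k$ vertices.*
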